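# The least sequential cardinal need not be real-valued measurable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keisler and Tarski asked in 1964 whether the least cardinal κ for which $2^\kappa$ carries a sequentially continuous, discontinuous real function is real-valued measurable. Starting from one measurable cardinal, we construct a model in which this cardinal is the continuum and there are no real-valued measurable cardinals. The large cardinal hypothesis is optimal. We replace the random algebra in Solovay's construction by an algebra $\mathbb B$ designed to control the quotient $j(\mathbb B)/G$. The algebra comes from a new, transfinite version of Talagrand's submeasure, which we construct in full.

## 1. Introduction

A cardinal κ is *sequential* if some function $2^\kappa\to\mathbb R$ is sequentially continuous but not continuous.

A *submeasure* on a Boolean algebra is a real-valued, monotone, subadditive function vanishing at 0. It is *exhaustive* if it tends to 0 along every disjoint sequence. A submeasure on a σ-complete algebra is *Maharam* if it tends to 0 along every sequence decreasing to 0. A *Maharam algebra* is a complete Boolean algebra with a strictly positive Maharam submeasure. Call a submeasure on a power set *diffuse* if it is nonzero and vanishes on singletons.

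A diffuse Maharam submeasure on $\mathcal P(\kappa)=2^\kappa$ is sequentially continuous. It is not continuous, since it vanishes on the dense family of finite sets. In particular, real-valued measurable cardinals are sequential.

**Problem** (Keisler–Tarski [KT]; see [BGJ, §6]). Is the least sequential cardinal real-valued measurable?

### Previous results

- Mazur [M] proved that no cardinal below the first weakly inaccessible is sequential.
- Antonovskii and Chudnovskii [AC] gave a positive answer under Martin's Axiom.
- Plebanek [P] reduced the problem to the uniform exhaustivity of sequentially continuous functionals.
- Balcar, Główczyński and Jech [BGJ, Theorem 6.2] proved that *an infinite cardinal κ is sequential if and only if $\mathcal P(\kappa)$ carries a diffuse Maharam submeasure*.
- Talagrand [T], building on Roberts [R] and Farah [Fa], constructed a Maharam algebra that is not a measure algebra. Perović and Veličković [PV] constructed such algebras of arbitrarily high countable rank.

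The examples in [T] and [PV] are completions of countable algebras, and do not decide the problem for power sets. The question was raised again by Uspenskij [U, §1] in 2021. I know of no earlier model separating the two notions.

### New results

**Theorem 1.** Let κ be measurable. There is a Maharam algebra $\mathbb B$ which forces the following.

1. $\mathfrak c=\kappa$, and every subset of $2^\omega$ of size less than $\mathfrak c$ has strong measure zero.
2. $\mathcal P(\mathfrak c)$ carries a diffuse Maharam submeasure whose null ideal is $\mathfrak c$-complete.
3. $\mathfrak c$ is the least sequential cardinal, and no cardinal $\theta\le\mathfrak c$ admits a diffuse σ-additive probability on $\mathcal P(\theta)$.

**Corollary 2.** The following statements are equiconsistent over ZFC:

- there is a measurable cardinal;
- $\mathfrak c$ is the least sequential cardinal, and there is no real-valued measurable cardinal.

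If they are consistent, the Keisler–Tarski problem is independent of ZFC + "there is a sequential cardinal".

The main work is a theorem of ZFC. Let λ be a nonzero ordinal and let $\Sigma_\xi$ ($\xi<\lambda$) be nonempty finite sets. Let $\mathcal C$ be the algebra of clopen subsets of $X=\prod_{\xi<\lambda}\Sigma_\xi$. For $\xi\le\eta\le\lambda$, let $\mathcal C_{\xi,\eta}$ consist of the clopen sets depending only on coordinates in $[\xi,\eta)$, and let $\mathcal C_\eta=\mathcal C_{0,\eta}$. The *section* of $A\in\mathcal C$ determined by $x\in X$ and $\xi\le\lambda$ is
$$A[x,\xi]=\{y\in X:(x{\restriction}\xi)\cup(y{\restriction}[\xi,\lambda))\in A\}.$$
Put $Z_{\zeta,\tau}=\{x:x(\zeta)=\tau\}$ for $\zeta<\lambda$ and $\tau\in\Sigma_\zeta$.

**Theorem 3.** There is a submeasure $\nu:\mathcal C\to[0,6]$ with the following properties.

- **(a)** $\nu(Z_{\zeta,\tau})\ge5$ for all $\zeta,\tau$.
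- **(b)** ν is exhaustive.
- **(c)** If $\nu(A)<\varepsilon$ and $\xi\le\lambda$, then $\nu\{x:\nu(A[x,\xi])\ge3\varepsilon\}\le2\varepsilon$.
- **(d)** For every $\varepsilon>0$ there is $N$ such that, whenever $\zeta_0<\dots<\zeta_{N-1}<\lambda$ and each $f_i:X\to\Sigma_{\zeta_i}$ has its fibres in $\mathcal C_{\zeta_i}$,
$$\nu\{x:x(\zeta_i)\ne f_i(x)\text{ for all }i<N\}\le\varepsilon.$$

### Method and related work

Solovay [S] made a measurable cardinal real-valued measurable by forcing with a measure algebra. The idea of Gitik and Shelah [GS, §2] is that the forcing $\mathbb B$ need not be a measure algebra. What matters is the quotient $j(\mathbb B)/G$, where $j$ is the ultrapower embedding. They build $\mathbb B$ on a product of length κ, twisting it cofinally often to destroy a feature of the random algebra while controlling the tail of $j(\mathbb B)$ above κ.

Our construction resembles theirs in outline, with a different twist. Property (d) makes the earlier reals null cofinally often. Property (c) lets the tail of $j(\mathbb B)$ induce a submeasure on $\mathcal P(\kappa)$.

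In proving Theorem 3 we use Roberts's thin sets and selection argument, Farah's large holes, and Talagrand's slowly varying weights, downward recursion and ultrafilter limit. The main change is that a thin set need not miss its holes: it need only have small sections over them. This allows exhaustivity to be proved past limit ordinals, where the finiteness of initial segments used in [T] is unavailable.

## 2. Sections and splitting

The map $A\mapsto A[x,\xi]$ is a Boolean homomorphism depending only on $x{\restriction}\xi$. For $\xi\le\eta$ it maps $\mathcal C_\eta$ into $\mathcal C_{\xi,\eta}$, and
$$A[x,\xi][y,\eta]=A[z,\eta],\qquad\text{where }z=(x{\restriction}\xi)\cup(y{\restriction}[\xi,\lambda)).\tag{1}$$
If $A$ depends only on a finite set $S$ of coordinates, then $A[x,\xi]$ is determined by $x{\restriction}(S\cap\xi)$. Thus any condition on $A[x,\xi]$ defines a set of points $x$ belonging to $\mathcal C_\xi$.

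For a submeasure ψ on $\mathcal C$, put
$$\|A\|^\psi_\xi=\max_x\psi(A[x,\xi]),\qquad H^\psi_{\eta,\varepsilon}(A)=\{x:\psi(A[x,\eta])<\varepsilon\}\in\mathcal C_\eta.$$
An omitted superscript always means ψ. Each $\|\cdot\|_\xi$ is a submeasure, and (1) gives
$$H_{\eta,\varepsilon}(A)[x,\xi]=H_{\eta,\varepsilon}(A[x,\xi])\qquad(\xi\le\eta).\tag{2}$$

We shall build points one interval at a time, using the following observation.

> **(∗)** Let $T\in\mathcal C_{\xi,\eta}$ and $F\in\mathcal C_\eta$, with $\psi(T)>\|F\|_\xi$. Any assignment $x{\restriction}\xi$ extends to an assignment $x{\restriction}\eta$ all of whose further extensions lie in $T\setminus F$.

Indeed, on $[\xi,\eta)$ use the coordinates of a point of $T\setminus F[x,\xi]$.

A *division* into $m$ intervals is a sequence $0=\xi_0\le\dots\le\xi_m=\lambda$. Empty intervals are allowed. A *decomposition* of $A$ along this division is a sequence of sets $A_j\in\mathcal C_{\xi_{j+1}}$ ($j<m$) whose union contains $A$. Its *ψ-cost* is $\sum_{j<m}\|A_j\|^\psi_{\xi_j}$.

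Say that ψ is *$(P,\theta)$-splitting* if, along every division into at most $P$ intervals, every $A\in\mathcal C$ has a decomposition of ψ-cost at most $\theta\psi(A)$.

**Lemma 4.** Fix a division and $i\le m$. Suppose $A_j\in\mathcal C_{\xi_{j+1}}$ and $\|A_j\|_{\xi_j}<\psi(X)$ for $i\le j<m$. Then every assignment below $\xi_i$ extends to a point outside $\bigcup_{i\le j<m}A_j$.

*Proof.* Apply (∗) successively with $T=X$. ∎

**Lemma 5.** Suppose ψ is $(P,2)$-splitting, $P\ge2$ and $\psi(X)>4$. Let $\psi(A)<\varepsilon$.

- **(i)** For every $\eta\le\lambda$, $\psi(X\setminus H_{\eta,2\varepsilon}(A))<2\varepsilon$.
- **(ii)** Fix a division into $m\le P$ intervals and $i\le m$. If $\varepsilon\le2$ and $A\in\mathcal C_{\xi_i,\lambda}$, then $A\subseteq\bigcup_{i\le j<m}A_j$ for some $A_j\in\mathcal C_{\xi_{j+1}}$ with $\|A_j\|_{\xi_j}<2\varepsilon$.

*Proof.* (i) Take a decomposition $(A_0,A_1)$ along $0,\eta,\lambda$ with $\psi(A_0)+\|A_1\|_\eta<2\varepsilon$. If $x\notin A_0$, then $A[x,\eta]\subseteq A_1[x,\eta]$. Hence $X\setminus H_{\eta,2\varepsilon}(A)\subseteq A_0$.

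(ii) Take a decomposition $(B_j)$ of cost less than $2\varepsilon\le4$. By Lemma 4, some $z$ lies outside all the $B_j$. Then $B_j[z,\xi_i]=\emptyset$ for $j<i$. So $A=A[z,\xi_i]$ is covered by the sets $A_j=B_j[z,\xi_i]$ with $j\ge i$. By (1), $\|A_j\|_{\xi_j}\le\|B_j\|_{\xi_j}$. ∎

## 3. The construction

**Definition.** For $n\ge1$, a set $A\in\mathcal C$ is *$(n,\psi)$-thin* if there are *cuts* $\eta_0\le\dots\le\eta_n\le\lambda$ such that
$$\psi\big(H_{\eta_{i+1},1/n}(A[x,\eta_i])\big)>1\qquad\text{for all }i<n,\ x\in X.$$

By (1), every section $A[z,\xi]$ with $\xi\le\eta_0$ is then $(n,\psi)$-thin with the same cuts.

For $k\ge1$, put $\theta_k=1+2^{-k-4}$ and $c_k=6-2^{-k}$. Start with $P_1=2$. Given $P_k$, choose an integer $a_k\ge2k+5$ so large that
$$(2P_k)^{1/a_k}+P_k2^{-a_k/2}\le\theta_k.\tag{3}$$
Then put
$$N_k=2^{ka_k},\qquad P_{k+1}=4N_k,\qquad w_k(n)=12\,n^{-1/a_k}.$$
Note that $P_k<2^{a_k}\le N_k<P_{k+1}$ and $w_k(N_k)=12\cdot2^{-k}$.

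Fix $p\ge1$. We define $\varphi_{k,p}$ for $k=p,p-1,\dots,1$. Let $\varphi_{p,p}$ be the submeasure equal to 6 on every nonempty set. Given $\psi=\varphi_{k+1,p}$, let $\varphi_{k,p}(A)$ be the minimum of
$$\psi(B)+\sum_{l=1}^s w_k(n_l)$$
over all clopen covers $A\subseteq B\cup A^1\cup\dots\cup A^s$ in which $s\ge0$, $1\le n_l\le N_k$, and $A^l$ is $(n_l,\psi)$-thin.

The trivial cover $B=A$ has value at most 6. By downward induction, only finitely many values at most 6 can occur, so the minimum exists. Clearly $\varphi_{k,p}$ is a submeasure and $\varphi_{k,p}\le\varphi_{k+1,p}$. Since an optimal cover has value at most 6, it satisfies
$$s\le2^{k-1},\qquad n_l\ge2^{a_k}\ge2^{2k+5}.\tag{4}$$

**Proposition 6.** For $1\le k\le p$:

- **(i)** $\varphi_{k,p}$ is $(P_k,\theta_k)$-splitting;
- **(ii)** $\varphi_{k,p}(Z_{\zeta,\tau})\ge c_k$ for all $\zeta,\tau$.

*Proof.* We use downward induction on $k$. For $k=p$, (ii) is clear. For (i), take $A$ as the last term of the decomposition and let the other terms be empty.

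Let $k<p$, and assume both statements for $\psi=\varphi_{k+1,p}$. Then Lemma 5 applies to ψ for divisions into at most $P_{k+1}$ intervals. Write $\varphi=\varphi_{k,p}$.

**Proof of (i).** Put $P=P_k$ and fix a division into $m\le P$ intervals. Since $\varphi\le\psi$, every $B$ has a decomposition of φ-cost at most $\theta_k\psi(B)$. Decompositions can be combined by termwise unions. By (4), it therefore suffices to prove:

> If $A$ is $(n,\psi)$-thin and $2^{a_k}\le n\le N_k$, then $A$ has a decomposition of φ-cost at most $\theta_kw_k(n)$.

Let $n'=\lfloor n/P\rfloor$, so that $n/(2P)\le n'\le n/2$. Some closed interval $[\xi_j,\xi_{j+1}]$ contains $n'+1$ consecutive terms of the sequence of cuts for $A$. Fix such a $j$ and put
$$A_j=X\setminus H_{\xi_{j+1},2/n}(A)\in\mathcal C_{\xi_{j+1}}.$$
Suppose $\eta\le\xi_{j+1}$ and $\psi(A[x,\eta])<1/n$. By (2) and Lemma 5(i),
$$\psi(A_j[x,\eta])=\psi\big(X\setminus H_{\xi_{j+1},2/n}(A[x,\eta])\big)<2/n\le1/n'.$$
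Thus $H_{\eta,1/n}(A)\subseteq H_{\eta,1/n'}(A_j)$ for all $\eta\le\xi_{j+1}$. By (2), the selected $n'+1$ cuts witness that $A_j$ is $(n',\psi)$-thin. They are all at least $\xi_j$, so every section $A_j[z,\xi_j]$ is also $(n',\psi)$-thin. Hence
$$\|A_j\|^\varphi_{\xi_j}\le w_k(n')\le(2P)^{1/a_k}w_k(n).$$

It remains to cover $A\setminus A_j$. Partition $X\setminus A_j$ into finitely many nonempty sets $C_u\in\mathcal C_{\xi_{j+1}}$, on each of which $A[x,\xi_{j+1}]$ has a constant value $R_u$. Then
$$\psi(R_u)<2/n,\qquad A\setminus A_j=\bigcup_u(C_u\cap R_u).$$
Lemma 5(ii) covers $R_u$ by sets $R_{u,i}\in\mathcal C_{\xi_{i+1}}$ ($j<i<m$) with $\|R_{u,i}\|^\psi_{\xi_i}<4/n$. Put $A_i=\bigcup_u(C_u\cap R_{u,i})$ for $i>j$, and $A_i=\emptyset$ for $i<j$.

For $i>j$, a section of $A_i$ at $\xi_i$ is either empty or a section of a single $R_{u,i}$. So $\|A_i\|^\varphi_{\xi_i}<4/n$. By (3), the φ-cost of the decomposition $(A_i)$ is at most
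$$(2P)^{1/a_k}w_k(n)+4P/n\le\big((2P)^{1/a_k}+Pn^{-1/2}\big)w_k(n)\le\theta_kw_k(n).$$

**Proof of (ii).** Suppose $\varphi(Z)<c_k$, where $Z=Z_{\zeta,\tau}$. Take an optimal cover $Z\subseteq B\cup A^1\cup\dots\cup A^s$. Then $\psi(B)<c_k$ and (4) holds. We shall construct a point of $Z$ outside this cover.

Let $\eta^l_0\le\dots\le\eta^l_{n_l}$ be cuts for $A^l$. By (4), $n_l\ge15s$. Reorder the sets as follows: for $l=1,\dots,s$ in turn, put in position $l$ a remaining set whose cut with index $15l$ is least. Then $\eta^l_{15l}\le\eta^{l+1}_{15l}$ for $l<s$.

Concatenate the blocks $(\eta^l_{15(l-1)},\dots,\eta^l_{15l})$, and add 0 at the start and λ at the end. This gives a division $(\xi_j)$ into $m=16s+1\le P_{k+1}$ intervals. Each $l$ has its own 15 indices $j$ for which $\xi_j,\xi_{j+1}$ are consecutive cuts for $A^l$.

By the induction hypothesis, $B$ has a decomposition $(B_j)$ such that the numbers $b_j=\|B_j\|_{\xi_j}$ satisfy
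$$\sum_jb_j\le\theta_{k+1}\psi(B)<c_k+2^{-k-2}<6.$$
Fewer than 12 indices have $b_j\ge1/2$, and only one interval $[\xi_j,\xi_{j+1})$ contains ζ. So for each $l$ we can choose one of its own indices, $j(l)$, with $b_{j(l)}<1/2$ and $\zeta\notin[\xi_{j(l)},\xi_{j(l)+1})$.

We construct $x$ in stages $j<m$, choosing its coordinates in $[\xi_j,\xi_{j+1})$ at stage $j$. At stage $j(l)$ we shall ensure that
$$R^l=A^l[x,\xi_{j(l)+1}]\quad\text{satisfies}\quad\psi(R^l)<1/n_l.\tag{5}$$
Immediately afterwards, we use Lemma 5(ii) to cover $R^l$ by sets $R^l_i\in\mathcal C_{\xi_{i+1}}$ ($j(l)<i<m$) with $\|R^l_i\|_{\xi_i}<2/n_l$.

At stage $j$, the set to be avoided is
$$F_j=B_j\cup\bigcup_{l:\,j(l)<j}R^l_j.$$
By (4), $\|F_j\|_{\xi_j}\le b_j+2^{-k-5}$. The target $T_j\in\mathcal C_{\xi_j,\xi_{j+1}}$ is
$$T_j=\begin{cases}H_{\xi_{j+1},1/n_l}(A^l[x,\xi_j])&\text{if }j=j(l),\\ Z&\text{if }\zeta\in[\xi_j,\xi_{j+1}),\\ X&\text{otherwise.}\end{cases}$$
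In the first case $\psi(T_j)>1>\|F_j\|_{\xi_j}$. In the other cases
$$\psi(T_j)\ge c_{k+1}=c_k+2^{-k-1}>\|F_j\|_{\xi_j}.$$
So (∗) lets us continue $x$ into $T_j\setminus F_j$. When $j=j(l)$, this gives (5).

The resulting point lies in $Z$. It avoids every $B_j$, so $x\notin B$. It avoids every $R^l_i$, so $x\notin R^l$, which means $x\notin A^l$. This contradicts the choice of the cover. ∎

## 4. Proof of Theorem 3

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and define the submeasure
$$\nu(A)=\lim_{p\to\mathcal U}\varphi_{1,p}(A).$$
By construction,
$$\text{if $A$ is $(N_k,\varphi_{k+1,p})$-thin for $\mathcal U$-almost all $p$, then }\nu(A)\le12\cdot2^{-k}.\tag{6}$$

**Property (a)** follows from Proposition 6(ii).

**Property (c).** The set $A$ has finitely many sections at ξ. So for $\mathcal U$-almost all $p$, we have $\varphi_{1,p}(A)<\varepsilon$, and every section of ν-value at least $3\varepsilon$ has $\varphi_{1,p}$-value at least $2\varepsilon$. Apply Lemma 5(i) to $\varphi_{1,p}$ and pass to the limit.

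**Property (d).** Take $N=N_k$, where $12\cdot2^{-k}\le\varepsilon$. Let $A$ be the set in (d). Use the cuts $\eta_i=\zeta_i$ for $i<N$, and $\eta_N=\lambda$. For $p>k$ and $\psi=\varphi_{k+1,p}$,
$$H_{\eta_{i+1},1/N}(A[x,\eta_i])\supseteq Z_{\zeta_i,f_i(x)},$$
because the relevant sections are empty. Thus $A$ is $(N,\psi)$-thin by Proposition 6(ii), and (6) applies.

Exhaustivity requires two lemmas.

**Lemma 7.** Let $k<p$, $\psi=\varphi_{k+1,p}$, $N=N_k$ and $L=2N+1$. Let $\gamma_0\le\dots\le\gamma_L\le\lambda$. Suppose $F_0,\dots,F_L\in\mathcal C$ are pairwise disjoint and $F_r\in\mathcal C_{\gamma_{r+1}}$ for $r<L$. Then $\psi(H_{\gamma_r,1/N}(F_r))>1$ for some $r\le L$.

*Proof.* Write $H_r=H_{\gamma_r,1/N}(F_r)$, and suppose $\psi(H_r)\le1$ for all $r$. The set $F=\bigcup_{r<L}F_r$ belongs to $\mathcal C_{\gamma_L}$ and is disjoint from $F_L$. Hence $F\subseteq H_L$, and $\psi(F)\le1$.

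The division $0,\gamma_0,\dots,\gamma_L,\lambda$ has $2N+3\le P_{k+1}$ intervals. Take a decomposition $(B_j)$ of $F$ along it with cost at most 2. The term belonging to $[\gamma_r,\gamma_{r+1})$ is $B_{r+1}$. For some $r<L$,
$$\|B_{r+1}\|_{\gamma_r}\le2/L<1/N.$$
Take also a decomposition $(C_j)$ of this $H_r$ with cost at most 2. Since $\psi(X)>4$, Lemma 4 gives a point $x$ outside all the sets $B_j\cup C_j$.

As $x\notin H_r$, the set $T=F_r[x,\gamma_r]\in\mathcal C_{\gamma_r,\gamma_{r+1}}$ has $\psi(T)\ge1/N$. By (∗) followed by Lemma 4, $x{\restriction}\gamma_r$ extends to a point $y\in T$ avoiding all $B_j$ with $j\ge r+1$. The point $y$ also avoids the $B_j$ with $j\le r$, since these belong to $\mathcal C_{\gamma_r}$. Thus $y\notin F$. But $y\in T$ and $y{\restriction}\gamma_r=x{\restriction}\gamma_r$ imply $y\in F_r$, a contradiction. ∎

**Lemma 8.** Suppose ν is exhaustive on a subalgebra containing sets $D_r$ ($r<\omega$), and $\nu(D_r)>\rho>0$ for all $r$. Then for every $L\ge1$ some point lies in $D_r$ for at least $L+1$ indices $r$.

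*Proof.* By exhaustivity, increasing sequences in this subalgebra are Cauchy for the pseudometric $\nu(A\triangle B)$. So we can choose $0=r_0<\dots<r_L$ such that, for each $q<L$, the set $U_q=\bigcup_{r_q\le r<r_{q+1}}D_r$ satisfies $\nu(D_r\setminus U_q)<\rho/L$ for all $r\ge r_{q+1}$. By subadditivity, $D_{r_L}$ meets $\bigcap_{q<L}U_q$. ∎

**Property (b).** We prove by induction on $\delta\le\lambda$ that ν is exhaustive on $\mathcal C_\delta$. The case $\delta=0$ is trivial. Let $(E_i)$ be a disjoint sequence in $\mathcal C_\delta$.

Suppose $\delta=\zeta+1$. Write $E_i=\bigcup_{\tau\in\Sigma_\zeta}(E_i^\tau\cap Z_{\zeta,\tau})$ with $E_i^\tau\in\mathcal C_\zeta$. For each τ the sets $E_i^\tau$ are disjoint. Hence $\nu(E_i)\le\sum_\tau\nu(E_i^\tau)\to0$.

Suppose δ is a limit ordinal. Fix $k$ and $\rho>0$. Put $N=N_k$, $L=2N+1$, and $\psi_p=\varphi_{k+1,p}$ for $p>k$. For $\xi\le\eta<\delta$, define
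$$D_p(i,\xi,\eta)=\big\{x:\psi_p\big(H^{\psi_p}_{\eta,1/N}(E_i[x,\xi])\big)\le1\big\}\in\mathcal C_\xi.$$
This set depends only on the finitely many coordinates on which $E_i$ depends. It therefore has a constant value $D(i,\xi,\eta)$ for $\mathcal U$-almost all $p$.

*Claim.* For every $\xi<\delta$ there is $\eta\in[\xi,\delta)$ such that $\nu(D(i,\xi,\eta))\le\rho$ for all but finitely many $i$.

Suppose this fails for ξ. Recursively choose $\xi=\gamma_0\le\gamma_1\le\cdots$ below δ and $i_0<i_1<\cdots$ such that
$$\nu(D(i_r,\xi,\gamma_r))>\rho,\qquad E_{i_r}\in\mathcal C_{\gamma_{r+1}}.$$
By the induction hypothesis for $\mathcal C_\xi$ and Lemma 8, some $x$ belongs to $D(i_r,\xi,\gamma_r)$ for $L+1$ indices $r(0)<\dots<r(L)$. Choose $p>k$ for which these $L+1$ sets equal the corresponding sets $D_p$. Then the disjoint sets $E_{i_{r(q)}}[x,\xi]$ and the ordinals $\gamma_{r(q)}$, for $q\le L$, contradict Lemma 7. This proves the claim.

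Applying the claim $N$ times gives $0=\eta_0\le\dots\le\eta_N<\delta$ such that, for all sufficiently large $i$,
$$\nu(D(i,\eta_r,\eta_{r+1}))\le\rho\qquad(r<N).$$
Fix such an $i$. Write $D^r=D(i,\eta_r,\eta_{r+1})$ and $E'=E_i\setminus\bigcup_{r<N}D^r$.

For $\mathcal U$-almost all $p$, we have $D^r=D_p(i,\eta_r,\eta_{r+1})$ for every $r<N$. For these $p$, the cuts $\eta_r$ witness that $E'$ is $(N,\psi_p)$-thin:

- If $x\in D^r$, then $E'[x,\eta_r]=\emptyset$, so $H^{\psi_p}_{\eta_{r+1},1/N}(E'[x,\eta_r])=X$.
- If $x\notin D^r$, the required inequality holds for $E_i$, and hence for its subset $E'$.

By (6), $\nu(E_i)\le12\cdot2^{-k}+N_k\rho$ for all large $i$. Letting $\rho\to0$ and then $k\to\infty$ gives $\limsup_i\nu(E_i)=0$. Theorem 3 is proved. ∎

## 5. The forcing extension

We use the following standard fact; see [T, §7] or [PV, §1]. If ν is a nonzero exhaustive submeasure on $\mathcal C$, then the metric completion of $\mathcal C/\{A:\nu(A)=0\}$ is a complete ccc Boolean algebra. On it, ν extends by continuity to a strictly positive Maharam submeasure.

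Let κ be measurable in $V$. Choose $h_\alpha\in\omega^\omega$, for $\alpha<\kappa$ zero or a limit, so that every member of $\omega^\omega$ occurs cofinally often. Apply Theorem 3 with
$$\lambda=\kappa,\qquad\Sigma_{\alpha+n}=\{0,1\}^{h_\alpha(n)}\quad(n<\omega).$$
Let $\mathbb B$ be the resulting Maharam algebra, and write $A^\bullet\in\mathbb B$ for the class of $A\in\mathcal C$. We identify a clopen set with its finite code, consisting of its least support and its projection to that support.

Let $G\subseteq\mathbb B$ be generic. Define $g(\zeta)=\tau$ if $Z_{\zeta,\tau}^\bullet\in G$. Then $A^\bullet\in G$ if and only if $g\in A$.

Maharam submeasures are countably subadditive, so the Borel–Cantelli argument gives:

> **(BC)** If $(b_n)\in V$ and $\sum_n\nu(b_n)<\infty$, then $b_n\in G$ for only finitely many $n$.

In particular, every $h\in\omega^\omega\cap V[G]$ is bounded by a function in $V$. To see this, choose $h'(n)$ with $\nu([\![\dot h(n)>h'(n)]\!])<2^{-n}$, apply (BC), and change finitely many values of $h'$.

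Since $\mathbb B$ is ccc and $|\mathbb B|\le\kappa^{\aleph_0}=\kappa$, cofinalities are preserved and $\mathfrak c\le\kappa$ in $V[G]$.

### 5.1. Proof of Theorem 1(1)

For $s\in2^{<\omega}$ let $O_s=\{r\in2^\omega:s\subseteq r\}$. Recall that $S\subseteq2^\omega$ has *strong measure zero* if, for every $h\in\omega^\omega$, it is covered by sets $O_{s_n}$ with $|s_n|\ge h(n)$.

Let $\dot r$ be a name for a member of $2^\omega$. There is $\beta<\kappa$ such that all the Boolean values $b_s=[\![s\subseteq\dot r]\!]$ lie in the metric closure of $\{A^\bullet:A\in\mathcal C_\beta\}$. We claim that for every limit $\alpha\in[\beta,\kappa)$,
$$\Vdash\ \dot r\in\bigcup_nO_{\dot g(\alpha+n)}.\tag{7}$$

Fix $\varepsilon>0$ and take $N$ from Theorem 3(d). For $n<N$ and $\tau\in\Sigma_{\alpha+n}$, choose $C_{n,\tau}\in\mathcal C_\beta$ so that
$$e=\bigvee_{n,\tau}(b_\tau\triangle C_{n,\tau}^\bullet)\quad\text{has}\quad\nu(e)<\varepsilon.$$
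Let $f_n(x)$ be the first τ with $x\in C_{n,\tau}$, or a fixed default value if there is none. The complement of $e$ forces $f_n(\dot g)=\dot r{\restriction}h_\alpha(n)$ for all $n<N$. By Theorem 3(d), the Boolean value of the failure of (7) has submeasure at most $2\varepsilon$. Since ε is arbitrary, (7) holds.

In $V[G]$, let $S\subseteq2^\omega$ have size less than κ, and let $h\in\omega^\omega$. Since κ is regular, every sufficiently large limit $\alpha<\kappa$ satisfies $S\subseteq\bigcup_nO_{g(\alpha+n)}$. We can choose such an α with $h_\alpha\ge h$. Thus $S$ has strong measure zero. As $2^\omega$ does not have strong measure zero, $\mathfrak c=\kappa$. ∎

### 5.2. Proof of Theorem 1(2)

Let $j:V\to M$ be an ultrapower embedding with critical point κ. Put $\mathcal C'=j(\mathcal C)$, $\nu'=j(\nu)$ and $\mathbb B'=j(\mathbb B)$. The codes of members of $\mathcal C$ are fixed by $j$. Hence $\mathcal C=\mathcal C'_\kappa$ and $\nu'{\restriction}\mathcal C=\nu$. By elementarity, $\nu'$ satisfies Theorem 3(c), in particular for $\xi=\kappa$.

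**Step 1: the tail submeasure.** In $V[G]$, define a submeasure on $\mathcal C'$ by
$$\sigma(A)=\nu'(A[g,\kappa]).$$
Only finitely many values of $g$ are used to form this section, so it belongs to $\mathcal C'$. For every sequence $(A_n)\in V$ of members of $\mathcal C'$,
$$\sum_n\nu'(A_n)<\infty\quad\Longrightarrow\quad\sum_n\sigma(A_n)<\infty.\tag{8}$$
Indeed, put $\varepsilon_n=\nu'(A_n)+2^{-n}$. The set $D_n=\{x:\nu'(A_n[x,\kappa])\ge3\varepsilon_n\}$ belongs to $\mathcal C$ and has $\nu(D_n)\le2\varepsilon_n$. By (BC), $g\notin D_n$ for all large $n$. For these $n$, $\sigma(A_n)<3\varepsilon_n$.

**Step 2: extension to $\mathbb B'$.** Given $b\in\mathbb B'$, choose in $V$ a sequence $(A_n)$ in $\mathcal C'$ with $\sum_n\nu'(b\triangle A_n^\bullet)<\infty$. Put
$$\sigma(b)=\lim_n\sigma(A_n).$$
Applying (8) to symmetric differences shows that the limit exists and is independent of the sequence. Taking unions and intersections of approximating sequences shows that σ is a submeasure on $\mathbb B'$. Also $\sigma(1)\ge5$.

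Implication (8) remains true for sequences $(b_n)\in V$ in $\mathbb B'$. To see this, suppose $\sum_n\nu'(b_n)<\infty$, and choose in $V$ sets $A_{n,i}$ with $\nu'(b_n\triangle A_{n,i}^\bullet)<2^{-n-i}$. Then
$$\sum_n\sigma(b_n)\le\sum_n\sigma(A_{n,0})+\sum_{n,i}\sigma(A_{n,i}\triangle A_{n,i+1}),$$
and the right side is finite by (8).

We also have
$$b\in\mathbb B\setminus G\quad\Longrightarrow\quad\sigma(j(b))=0.\tag{9}$$
For this, choose in $V$ sets $A_n\in\mathcal C$ with $\sum_n\nu(b\triangle A_n^\bullet)<\infty$. By elementarity, the same sequence approximates $j(b)$ in $\mathbb B'$ with the same errors. By (BC), $g\notin A_n$ for all large $n$, and then $A_n[g,\kappa]=\emptyset$.

**Step 3: transfer to $\mathcal P(\kappa)$.** For $a\in\mathbb B^\kappa\cap V$, put
$$S(a)=\{\alpha<\kappa:a(\alpha)\in G\},\qquad\pi(a)=j(a)(\kappa)\in\mathbb B'.$$
Both maps are Boolean homomorphisms. Both preserve suprema and infima of families in $V$ of size less than κ: for $S$ this is genericity, and for π it holds because $j$ has critical point κ. By taking Boolean values, every ordinal-indexed sequence of subsets of κ in $V[G]$ is the image under $S$ of a sequence in $V$.

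Define
$$\mu(S(a))=\sigma(\pi(a)).$$
To see that this is well defined, suppose $S(a)=S(a')$. Then $b=\bigvee_\alpha(a(\alpha)\triangle a'(\alpha))\notin G$, and $\pi(a)\triangle\pi(a')\le j(b)$. Now (9) gives $\sigma(\pi(a))=\sigma(\pi(a'))$.

Thus μ is a submeasure on the full power set of κ in $V[G]$, and $\mu(\kappa)\ge5$. It vanishes on singletons, since $\kappa\notin j(\{\alpha\})$ for $\alpha<\kappa$.

Suppose $S_n$ decreases to $\emptyset$. Choose $(a_n)\in V$ with $S(a_n)=S_n$. Replacing $a_n$ by $(\bigwedge_{i\le n}a_i)\setminus\bigwedge_{i<\omega}a_i$, we may assume that $a_n$ decreases to 0. Then $\pi(a_n)$ decreases to 0. This sequence belongs to $M$, so $\nu'(\pi(a_n))\to0$. Apply (8) to a summable subsequence chosen in $V$. By monotonicity, $\mu(S_n)\to0$. Hence μ is Maharam.

Finally, suppose $\gamma<\kappa$, $(a_\beta)_{\beta<\gamma}\in V$, and every $S(a_\beta)$ is μ-null. Since $\mathbb B'$ is ccc in $M$, there is a countable $I\subseteq\gamma$ in $M$ with $\bigvee_{\beta<\gamma}\pi(a_\beta)=\bigvee_{\beta\in I}\pi(a_\beta)$. Therefore
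$$\mu\Big(\bigcup_{\beta<\gamma}S(a_\beta)\Big)=\mu\Big(\bigcup_{\beta\in I}S(a_\beta)\Big)=0.$$
So the null ideal is κ-complete. ∎

### 5.3. Proof of Theorem 1(3)

Work in $V[G]$. By part (2), $\mathfrak c$ is sequential.

Suppose a smaller cardinal is sequential. By the theorem of [BGJ] quoted in §1, there are $S\subseteq2^\omega$ with $|S|<\mathfrak c$ and a diffuse Maharam submeasure $\mu_0$ on $\mathcal P(S)$. For every $r\in2^\omega$ we have $\mu_0(S\cap O_{r\restriction l})\to0$ as $l\to\infty$. Fix $\varepsilon>0$. By compactness, there is $h\in\omega^\omega$ such that $\mu_0(S\cap O_s)\le\varepsilon2^{-n}$ whenever $|s|\ge h(n)$. Since $S$ has strong measure zero, $\mu_0(S)\le2\varepsilon$. Thus $\mu_0(S)=0$, a contradiction.

For the last assertion we use a classical Fubini argument; see [Fr] for stronger results of this kind. Suppose the assertion fails. Let $\theta\le\mathfrak c$ be least such that $\mathcal P(\theta)$ carries a diffuse σ-additive probability $m$. By minimality, sets of size less than θ are $m$-null.

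The measure $m$ is atomless, because no subset of $2^\omega$ carries a nonprincipal countably complete ultrafilter. Repeated bisection therefore gives a map $f:\theta\to2^\omega$ whose image measure agrees with Lebesgue measure on Borel sets.

By part (1), for each $\alpha<\theta$ there is a Lebesgue null $G_\delta$ set $K_\alpha$ containing $\{f(\beta):\beta<\alpha\}$. Write $K_\alpha=\bigcap_nU_{\alpha,n}$ with $U_{\alpha,n}$ open. The set
$$\{(\alpha,y):y\in K_\alpha\}=\bigcap_n\bigcup_{s\in2^{<\omega}}\{\alpha:O_s\subseteq U_{\alpha,n}\}\times O_s$$
belongs to the product of $\mathcal P(\theta)$ and the Borel σ-algebra. By Fubini's theorem,
$$K=\{y:m\{\alpha:y\in K_\alpha\}>0\}$$
is a Lebesgue null Borel set. But $f(\beta)\in K_\alpha$ for every $\alpha>\beta$, so $K$ contains the range of $f$. This gives $1=m(f^{-1}K)=0$, a contradiction. Theorem 1 is proved. ∎

### 5.4. Proof of Corollary 2

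Start with a measurable κ. Cutting off the universe at the next strongly inaccessible cardinal if necessary, assume there is none above κ. By Ulam's theorem (see [Fr]), a real-valued measurable cardinal above $\mathfrak c$ is measurable. Such a cardinal in $V[G]$ would be strongly inaccessible in $V$ and larger than κ. So by Theorem 1, in $V[G]$ the continuum is the least sequential cardinal and there is no real-valued measurable cardinal.

Conversely, a sequential cardinal carries a diffuse Maharam submeasure by [BGJ]. Its null ideal is a proper $\aleph_1$-saturated σ-ideal containing all singletons. By Solovay [S], the existence of such an ideal implies that there is an inner model with a measurable cardinal.

Finally, if a measurable cardinal is consistent, then it is consistent with CH, and hence with Martin's Axiom. In such a model sequential cardinals exist, and the least one is real-valued measurable by [AC]. Together with $V[G]$, this proves independence. ∎
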